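\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\epsilon}

\title{Deterministic Fully Dynamic Matching with Ratio Below Two\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two deterministic results on maintaining a large matching in a general $n$-node graph under edge insertions and deletions. (1) A $(2-\Omega(\log\log n/\log n))$-approximate maximum matching can be maintained in $O(\poly\log n)$ worst-case update time. (2) For every constant $\gamma<2$ and every sufficiently large $K\le\log n$, a $(2-\gamma/K)$-approximate maximum matching can be maintained in $O(n^{1/K}K^7\log^2 n)$ worst-case update time.

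Result (1) takes the $(2+\epsilon)$ ratio of Bhattacharya, Henzinger and Nanongkai [STOC 2016] below two. Previously, no deterministic algorithm with polylogarithmic update time achieved ratio $2$, and no randomized one achieved $2-1/\poly\log n$ while maintaining the matching itself. Result (2) replaces an advantage over two that was at best exponentially small in $K$ by one of order $1/K$. Both come from an asymptotically optimal algorithm for fractional matching when the edges arrive in $K$ batches.
\end{abstract}

\section{Introduction}

An $n$-node graph starts with no edges and changes by one edge insertion or deletion at a time. The {\em dynamic matching} problem asks us to keep a matching whose size is within a factor $\alpha$ of the maximum after every such update. We distinguish the {\em matching version}, where the matching itself is maintained, from the easier {\em value version}, where an estimate of its size is enough. Unless we say otherwise, we mean the matching version.

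Onak and Rubinfeld~\cite{OR10} obtained a constant ratio in polylogarithmic update time, and asked whether the ratio can be brought below $2$. A maximal matching has ratio $2$, and randomized algorithms maintain one in logarithmic or constant amortized time against an oblivious adversary~\cite{BGS11,Sol16}. Bhattacharya, Henzinger and Nanongkai~\cite{BHN16} gave a deterministic algorithm with ratio $2+\eps$ and $\poly(\log n,1/\eps)$ amortized update time. Their update time has since been lowered~\cite{BK21,BKSiW24} and made worst-case~\cite{Kis22}, but the ratio has not changed. The fastest deterministic algorithm for maximal matching takes $n^{1/2+o(1)}$ time per update~\cite{CKS26}, improving on~\cite{BBKS25}. Ratios below $2$ in polylogarithmic time are known for the value version only, by randomized algorithms~\cite{Beh23,BKSW23,ABR24}.

\medskip\noindent
A second line of work allows a small polynomial update time. For bipartite graphs,~\cite{BHN16} solves the value version with ratio $2-\Theta(10^{-K})$ in $O(n^{2/K})$ time. This was extended to the matching version~\cite{Waj20,BK21} and, with randomization, to general graphs~\cite{BLM20}. The closest work to ours is that of Behnezhad and Khanna~\cite{BeK22}. In graphs of maximum degree $\Delta$, their randomized algorithm has update time $\Delta^{1/K}\poly\log n$ for constant $K$, and its advantage over $2$ is shown to be at least $2^{-2^{O(K)}}$. To our knowledge, all earlier bounds on this advantage decay at least exponentially in $K$. Polylogarithmic update time needs $K=\Omega(\log n/\log\log n)$, and there such an advantage is smaller than the rounding errors of the algorithms. Finally, the update times of the $(1+\eps)$-approximation algorithms in~\cite{BG24,AKK25} depend on the density of ordered Ruzsa--Szemer\'edi graphs, which is known to be more than polylogarithmic.

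\medskip\noindent{\bf Our Results.} We improve both lines of work with one algorithm.

\begin{theorem}\label{th:polylog}
For every constant $C>0$ and all sufficiently large $n$, there is a deterministic algorithm that maintains a $\left(2-C\,\frac{\log\log n}{\log n}\right)$-approximate maximum matching in a general graph in $O(\poly\log n)$ worst-case update time.
\end{theorem}

\begin{theorem}\label{th:tradeoff}
For every constant $\gamma\in(0,2)$ there is a $K_0$ such that the following holds for all integers $K_0\le K\le\log n$. In a general graph whose degrees never exceed a given bound $\Delta\le n$, we can deterministically maintain a $(2-\gamma/K)$-approximate maximum matching in $O(\Delta^{1/K}K^7\log^2 n)$ worst-case update time.
\end{theorem}

Theorem~\ref{th:polylog} is the case $\gamma=1$, $\Delta=n$, $K=\lfloor\log n/(C\log\log n)\rfloor$ of Theorem~\ref{th:tradeoff}, since then $n^{1/K}\le\log^{2C}n$. Taking $K=\lfloor\log n\rfloor$ instead gives ratio $2-1/\log n$ in $O(\log^9n)$ time. Being deterministic, the algorithms work against an adaptive adversary. We stress that the advantage in Theorem~\ref{th:polylog} tends to zero. We do not achieve ratio $2-\Omega(1)$ in polylogarithmic time, and we do not improve the explicit ratios of~\cite{BeK22} for $K\le4$.

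The core of the proof concerns an online problem introduced by Lee and Singla~\cite{LS20}. The edges of a graph arrive in $K$ batches. After each batch the algorithm fixes the weights of the new edges forever, and the weights must form a fractional matching. Lee and Singla obtained ratio $2-2^{-O(K)}$, and an instance of Gamlath et al.~\cite{GKMSW19} rules out anything better than $2-O(1/K)$. We close this gap, including the leading constant.

\begin{theorem}\label{th:batch}
The optimal competitive ratio for fractional matching with $K$ batches of edges is $2-(2+o(1))/K$ as $K\to\infty$.
\end{theorem}

Wajc~\cite{Waj26} recently showed that the optimal advantage is $\Theta(1/n)$ when edges arrive one by one in an $n$-node graph. Theorem~\ref{th:batch} depends only on the number of batches and not on the size of the graph, which is what the dynamic application needs.

Several ingredients are borrowed. Raising node prices together with edge weights is the usual primal-dual method of online matching, see e.g.~\cite{WW15}, and Feng and Niazadeh~\cite{FN22} use a different convex program in each stage when {\em nodes} arrive in batches. The hierarchy of lazily rebuilt levels, each passing its uncovered edges to the next, follows~\cite{BHN16,BeK22}. Our local search is a nonlinear version of the one for edge-degree constrained subgraphs~\cite{BS15}, and degree splitting is used as in~\cite{BHN16}. The main new ingredient is the family of {\em rate functions} in Theorem~\ref{th:rates}.

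\medskip\noindent{\bf Organization.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:batch} constructs the rate functions and proves Theorem~\ref{th:batch}. Section~\ref{sec:dynamic} proves Theorem~\ref{th:tradeoff}. Section~\ref{sec:open} lists open problems.

\subsection{Notations and preliminaries}\label{sec:prelim}

The input graph is $G=(V,E)$, and logarithms are to base two. For a set or multiset $E'$ of edges, $\deg_v(E')$ is the number of its edges at node $v$, and $\Opt(E')$ is the size of a maximum matching in it. For edge weights $w\ge0$ we write $W_v(w)$ for the total weight at $v$, and $w(E')$ for the total weight on $E'$. We call $w$ a {\em fractional matching} if $W_v(w)\le1$ for all $v$. We use three known results.

\begin{theorem}[\cite{Edm65}]\label{th:edmonds}
Let $w$ be a fractional matching that puts weight at most $s$ inside every set of $2s+1$ nodes, for all $s\ge1$. Then the support of $w$ contains a matching of size at least $w(E)$.
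\end{theorem}

\begin{theorem}[\cite{DP14}]\label{th:static}
A $(1+\eps)$-approximate maximum matching in a graph with $m$ edges can be computed deterministically in $O(m\eps^{-1}\log\eps^{-1})$ time.
\end{theorem}

\begin{theorem}[\cite{GP13}; see also \cite{BeK22}]\label{th:gp}
In a dynamic graph whose degrees never exceed $d$, a $(1+\eps)$-approximate maximum matching can be maintained deterministically in $O(d/\eps^2)$ worst-case update time.
\end{theorem}

We also need the standard degree-splitting routine.

\begin{lemma}\label{lm:split}
Let $F$ be a multiset of edges with multiplicities at most two. In $O(|F|\log n)$ time we can find $F'\subseteq F$ with no repeated edge such that $|F'|\ge|F|/2$ and $\deg_v(F')\le\deg_v(F)/2+1$ for all $v$.
\end{lemma}

\begin{proof}
Keep one copy of each doubled edge. In the graph of the single edges, join all nodes of odd degree to a dummy node. Color the edges of each component alternately along an Euler tour, starting at the dummy node in its component. At every original node, each color gets at most half of the single edges plus one. Keep the color that has more original edges.
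\end{proof}

\section{Edges Arriving in Batches}\label{sec:batch}

\subsection{Rate functions}

\begin{theorem}\label{th:rates}
Fix $\gamma\in(0,2)$, let $K$ be sufficiently large, and put $\alpha=2-\gamma/K$. There are functions $\sigma_1,\dots,\sigma_K:[0,1]\to[1/3,2/3]$ with the following properties.
\begin{enumerate}
\item Each $\sigma_j$ is nondecreasing and $(1/18)$-Lipschitz.
\item $\sigma_j(y)+\sigma_j(1-y)=1$ for all $j$ and $y$.
\item For every sequence $0=y_0\le y_1\le\dots\le y_K\le1$,
\begin{equation}\label{eq:rates}
\sum_{j=1}^K\frac{y_j-y_{j-1}}{\sigma_j(y_j)}\le\alpha .
\end{equation}
\end{enumerate}
\end{theorem}

The proof appears in Section~\ref{sec:rates}. We extend each $\sigma_j$ by $\sigma_j(y)=\sigma_j(1)$ for $y>1$. The next observation uses only the range of $\sigma_j$ and property 1.

\begin{observation}\label{ob:slope}
For $a\in[0,1]$, the function $y\mapsto(y-a)/\sigma_j(y)$ has slope between $1$ and $3$ on $[a,\infty)$.
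\end{observation}

\begin{proof}
Almost everywhere the slope is $1/\sigma_j-(y-a)\sigma_j'/\sigma_j^2$. The first term lies in $[3/2,3]$ and the subtracted term lies in $[0,1/2]$.
\end{proof}

For $0\le j\le K$ and $y\in[0,1]$, let $R_j(y)$ be the maximum of $\sum_{i\le j}(y_i-y_{i-1})/\sigma_i(y_i)$ over all sequences $0=y_0\le\dots\le y_j\le y$. Thus $R_0=0$, each $R_j$ is nondecreasing, and $R_j\le\alpha$ by equation~\eqref{eq:rates}. Appending the term $y$ to a sequence shows that
\begin{equation}\label{eq:R}
R_{j-1}(a)+\frac{y-a}{\sigma_j(y)}\le R_j(y)\qquad\text{for }0\le a\le y\le1 .
\end{equation}

\subsection{An overview of our approach: Proof of Theorem~\ref{th:batch}}\label{sec:overview}

\paragraph{The algorithm.} Every node $v$ has a {\em price} $y_v$, initially zero. In batch $j$, a node that receives additional weight $\ell$ raises its price from $y_v$ to $h_v(\ell)$, the solution $h\ge y_v$ of
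\begin{equation}\label{eq:price}
h-y_v=\alpha\,\sigma_j(h)\,\ell .
\end{equation}
By Observation~\ref{ob:slope}, $h_v$ is well defined, continuous, increasing and unbounded. We choose the weights $x\ge0$ on the batch $E_j$ to minimize the convex function
\[
\sum_v\int_0^{W_v(x)}h_v(\ell)\,d\ell\;-\;x(E_j).
\]
Write $h_v$ for the new price of $v$. At the minimum, every edge $(u,v)\in E_j$ has $h_u+h_v\ge1$, with equality if $x(u,v)>0$. In particular, no price exceeds $1$. By equation~\eqref{eq:price} and property 2, the sum of the prices grows by
\[
\alpha\sum_{(u,v)\in E_j}x(u,v)\,\bigl(\sigma_j(h_u)+\sigma_j(h_v)\bigr)=\alpha\cdot x(E_j).
\]
The final prices therefore form a fractional vertex cover of value $\alpha$ times the total weight assigned. No fractional matching is larger than such a cover. Moreover, a node whose successive prices are $y_1,\dots,y_K$ receives total weight $\frac1\alpha\sum_j(y_j-y_{j-1})/\sigma_j(y_j)\le1$. So the weights form a fractional matching, and the ratio is at most $\alpha=2-\gamma/K$.

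\paragraph{The lower bound.} We recall the argument of~\cite{GKMSW19}. The nodes are $u_1,\dots,u_K,v_1,\dots,v_K$, and batch $j$ is the matching $\{(u_i,v_{j+1-i}):1\le i\le j\}$. Let $X_j$ be the (expected) weight that an $\alpha$-competitive algorithm puts on batch $j$. All later batches could be empty, so $X_1+\dots+X_j\ge j/\alpha$. Give $u_i$ and $v_i$ the multiplier $\lambda_i=\max(0,K/2+1-i)$. The multipliers on an edge of batch $j$ add up to at least $K+1-j$. Hence
\[
\frac{K(K+1)}{2\alpha}\le\sum_j(K+1-j)X_j\le2\sum_i\lambda_i\le\frac{(K+1)^2}{4},
\]
which gives $\alpha\ge2-2/(K+1)$. Since $\gamma<2$ was arbitrary, Theorem~\ref{th:batch} follows. \qed

\paragraph{From batches to updates.} The dynamic algorithm manufactures its own batches. The first batch is the whole graph. It is processed with a tiny cap on the edge weights, so that the result survives many deletions. Only edges that reach the cap can remain uncovered by the prices, and they form a sparser graph. These edges, together with the recently inserted ones, make up the second batch, which gets a larger cap and is recomputed more often. After $K-1$ such levels, what remains is sparse enough for a static matching algorithm.

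\subsection{Constructing the rate functions: Proof of Theorem~\ref{th:rates}}\label{sec:rates}

The constant functions $\sigma_j=1/2$ make the sum in equation~\eqref{eq:rates} equal to $2y_K$. We tilt $\sigma_j$ by an amount $b_j$ that grows with $j$. Since $1/\sigma$ is convex, this adds a term of order $b_j^2$ to the sum. In return, a sequence with long steps loses something because the rate is read at the upper end of each step. A sequence with many short steps loses something because it meets a larger tilt in its upper half than in its lower half. One of these savings has order at least $b_j/\sqrt K$, which suggests $b_j=\Theta(1/\sqrt K)$.

\paragraph{The construction.} For a constant $T>0$, let $f$ be the density of a standard Gaussian conditioned on $[-T,T]$. Let $z:[0,1]\to[-T,T]$ be the inverse of its distribution function. Then $z$ is smooth, $z(1-y)=-z(y)$, and $z'=1/f(z)\ge1/f(0)$. Define
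\[
\Psi(y)=f(z(y))-f(T),\qquad q(y)=\Psi(y)\,z'(y),\qquad\Gamma=\int_0^1z(y)^2\,dy .
\]
The function $\Psi$ vanishes at $0$ and $1$ and is positive in between. From $f'(s)=-sf(s)$ we get $\Psi'=-z$. Also $q=1-f(T)/f(z)\in[0,1]$. Integration by parts now gives
\begin{equation}\label{eq:q}
\int_0^1\sqrt q\;\ge\;\int_0^1q\;=\;\Gamma .
\end{equation}
The number $\Gamma$ is the variance of the conditioned Gaussian, and it tends to $1$ as $T\to\infty$. We can thus fix rational constants $T$, then $\eta\in(0,1)$, and then $\rho\in(0,1/2)$, such that
\begin{equation}\label{eq:constants}
\frac{2\Gamma}{1+2\eta}-\frac{4\rho(1+T^2)}{\eta}>\gamma .
\end{equation}
In the rest of the proof, asymptotic notation refers to $K\to\infty$. It may hide these constants, and it is uniform over $j$ and over the sequence $(y_j)$. Put $N=(1+\eta)K$ and $N'=(1+2\eta)K$, and for $0\le j\le K$ define
\[
b_j=\sqrt{\frac1{N-j}-\frac1{N'}},\qquad\sigma_j(y)=\frac{1+b_jz(y)}2 .
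\]
We have $b_j=\Theta(K^{-1/2})$ and $b_j^2\le1/(N-j)\le1/(\eta K)$. Further, for $j\ge1$,
\begin{equation}\label{eq:db}
b_j-b_{j-1}\ge\frac{b_j^2-b_{j-1}^2}{2b_j}\ge\frac1{2b_j(N-j+1)^2}=\Omega(K^{-3/2}).
\end{equation}
For large $K$, the range of $\sigma_j$ and properties 1 and 2 are immediate. It remains to prove equation~\eqref{eq:rates}.

\paragraph{Expanding the sum.} By Observation~\ref{ob:slope} we may assume that $y_K=1$. Let $\delta_j=y_j-y_{j-1}$, so that $\sum_j\delta_j=1$, and let $S$ be the left side of equation~\eqref{eq:rates}. Expanding $2/(1+b_jz)$ gives
\begin{equation}\label{eq:S}
S=2-2A+2Q+O(K^{-3/2}),\quad\text{where}\quad A=\sum_j\delta_jb_jz(y_j),\quad Q=\sum_j\delta_jb_j^2z(y_j)^2 .
\end{equation}
Let $D_j=\int_{y_{j-1}}^{y_j}(z(y_j)-z(y))\,dy\ge\delta_j^2/(2f(0))$. Then $\delta_jz(y_j)=D_j+\Psi(y_{j-1})-\Psi(y_j)$. Summing by parts, and using $\Psi(y_0)=\Psi(y_K)=0$, we obtain
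\begin{equation}\label{eq:A}
A=\sum_{j=1}^Ka_j,\qquad a_j=(b_j-b_{j-1})\Psi(y_{j-1})+b_jD_j .
\end{equation}
Both terms of $a_j$ are nonnegative. Let $J=\{j\in[1,K]:\rho\le y_{j-1}\le1-\rho\}$, which is a set of consecutive indices. We consider two cases.

\medskip\noindent{\em Case 1. Some $\delta_j\ge K^{-1/6}$, or $|J|\ge K^{2/3}$.} In the first event, $b_jD_j=\Omega(K^{-5/6})$. In the second, equation~\eqref{eq:db} shows that each $j\in J$ has $a_j=\Omega(K^{-3/2})$. Either way $A=\Omega(K^{-5/6})$. Since $Q=O(1/K)$, we get $S\le2-\gamma/K$ for large $K$.

\medskip\noindent{\em Case 2. All $\delta_j<K^{-1/6}$, and $|J|<K^{2/3}$.} The intervals $[y_{j-1},y_j]$ with $j\in J$ tile an interval whose ends are within $K^{-1/6}$ of $\rho$ and $1-\rho$. Fix $i\in J$ and let $\kappa=b_i^2$. Since $|J|=o(K)$, every $j\in J$ satisfies
\[
b_j^2=(1+o(1))\,\kappa,\qquad\frac1{N-j+1}=(1+o(1))\Bigl(\kappa+\frac1{N'}\Bigr).
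\]
Since $z'$ is positive and uniformly continuous, $D_j=(1+o(1))\,z'(y_{j-1})\,\delta_j^2/2$. The AM--GM inequality and equation~\eqref{eq:db} therefore give, for $j\in J$,
\[
a_j\ge\frac{\sqrt{2\Psi(y_{j-1})D_j}}{N-j+1}\ge(1-o(1))\Bigl(\kappa+\frac1{N'}\Bigr)\,\delta_j\sqrt{q(y_{j-1})}.
\]
Adding these bounds produces a Riemann sum for $\int_\rho^{1-\rho}\sqrt q$, and this integral is at least $\Gamma-2\rho$ by equation~\eqref{eq:q}. As $\kappa+1/N'\le1/(\eta K)$, we conclude that
\[
A\ge\Bigl(\kappa+\frac1{N'}\Bigr)\Gamma-\frac{2\rho}{\eta K}-o(1/K).
\]
In the same way, the indices in $J$ contribute at most $\kappa\Gamma+o(1/K)$ to $Q$. The other steps have total length at most $2\rho+o(1)$. Hence
\[
Q\le\kappa\Gamma+\frac{2\rho T^2}{\eta K}+o(1/K).
\]
The terms $\kappa\Gamma$ cancel in equation~\eqref{eq:S}, leaving
\[
S\le2-\frac1K\left(\frac{2\Gamma}{1+2\eta}-\frac{4\rho(1+T^2)}\eta-o(1)\right).
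\]
By equation~\eqref{eq:constants}, this is at most $2-\gamma/K$ for large $K$. \qed

\section{The Dynamic Algorithm for General Graphs}\label{sec:dynamic}

\subsection{Setting some parameter values}

Fix $\gamma$ as in Theorem~\ref{th:tradeoff}. We take the rate functions of Theorem~\ref{th:rates} for $\gamma'=(\gamma+2)/2$, so from now on $\alpha=2-\gamma'/K\in[1,2]$. Let $\eps=1/(cK^2)$, where $c$ is a large integer that depends only on $\gamma$. In particular, $13K\eps\le1$ and $\eps\le1/8$. Let $B$ be the least power of two that is at least $\max(4,\Delta^{1/K})$.

The algorithm runs one copy for each {\em scale} $\mu\in\{1,2,4,\dots,2^{\lceil\log n\rceil}\}$, which is a guess for $\Opt(E)$. For a given scale we define
\begin{equation}\label{eq:param}
\beta_j=B^{K-j}/\eps\quad\text{and}\quad P_j=\eps\mu\beta_j\quad\text{for }0\le j\le K-1,\qquad P_K=\lceil\eps\mu\rceil .
\end{equation}
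These are integers with $\beta_0\ge\Delta$, $\beta_j\ge4/\eps$ and $P_{j+1}\le P_j/4$. Level $j$ will use edge weights $1/\beta_j$, and it will be recomputed every $P_j$ updates.

We only need the values of the $\sigma_j$ up to an additive error that is a small multiple of $\eps$. They are tabulated once, in $\poly(K)$ time. Sets of nodes and edges are kept in balanced search trees.

\subsection{Summary of a graph}

\begin{definition}\label{def:summary}
Let $0\le j\le K-1$. A {\em level-$j$ summary} of an edge-set $E'$ is a triple $(y,F,U)$. Here $y$ gives each node a price in $[0,1]$ that is a multiple of $\eps$, $F$ is a multiset of edges of $E'$ with multiplicities at most two, and $U\subseteq E'$. We require the following.
\begin{enumerate}
\item[(S1)] Every edge $(u,v)\in E'\setminus U$ has $y_u+y_v\ge1-12\eps$.
\item[(S2)] Every node $v$ has $\deg_v(U)\le3\beta_j$.
\item[(S3)] $\sum_vy_v\le(1+\eps)\,\alpha\,|F|/\beta_j+13j\eps\mu$.
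\item[(S4)] Every node $v$ has $\deg_v(F)/\beta_j\le R_j(y_v)/\alpha+13j\eps$.
\end{enumerate}
Only nonzero prices are stored. The {\em size} of the summary is their number plus $|F|+|U|$.
\end{definition}

Think of each element of $F$ as carrying weight $1/\beta_j$. Then (S3) says that the weights pay for the prices, and (S4) says that every node has room left for the later levels. The set $U$ holds the edges that the prices may fail to cover. Since $\Delta\le\beta_0$, the triple $(0,\emptyset,E')$ is a level-$0$ summary of the graph at any time.

The next two lemmas hold for every scale, whether or not it is a good guess.

\begin{lemma}\label{lm:advance}
Let $1\le j\le K-1$. Suppose we are given a level-$(j-1)$ summary of $E'$ of size $s$, and a list of at most $2P_{j-1}$ updates that turns $E'$ into $E''$. Then we can compute a level-$j$ summary $(y,F,U)$ of $E''$ in $O((s+P_{j-1})\log n+B|U|/\eps^2)$ time.
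\end{lemma}

\begin{lemma}\label{lm:extract}
Suppose we are given a level-$(K-1)$ summary of $E'$ of size $s$, and a list of at most $2P_{K-1}$ updates that turns $E'$ into $E''$. Then in $O((s+P_{K-1})\,\eps^{-1}\log n)$ time we can compute a matching $M\subseteq E''$ with
\[
\Opt(E'')\le(1+O(K\eps))\,\alpha\,|M|+O(K\eps\mu).
\]
\end{lemma}

\paragraph{Roadmap.} Section~\ref{sec:sub} describes two subroutines. Sections~\ref{sec:advance} and~\ref{sec:extract} use them to prove the two lemmas. Section~\ref{sec:schedule} schedules these computations and bounds the update time.

\subsection{Two subroutines}\label{sec:sub}

\paragraph{The subroutine CATCH-UP.} The input is a level-$(j-1)$ summary $(y,F,U)$ of $E'$, where $1\le j\le K$, and at most $2P_{j-1}$ updates that turn $E'$ into $E''$. We remove from $F$ and $U$ every edge that occurs in an update. Let $I$ be the set of those updated edges that belong to $E''$. We raise to $1$ the price of each node $v$ with $\deg_v(I)>\beta_{j-1}$. Finally, we add to $U$ the edges of $I$ that have no such endpoint. This takes $O((s+P_{j-1})\log n)$ time on a summary of size $s$.

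\begin{claim}\label{cl:catchup}
Afterwards $F$ and $U$ consist of edges of $E''$, and (S1) and (S4) hold for $E''$ at level $j-1$. Further, $\deg_v(U)\le4\beta_{j-1}$ for all $v$, and
\begin{equation}\label{eq:catchup}
\sum_vy_v\le(1+\eps)\,\alpha\,|F|/\beta_{j-1}+13j\eps\mu .
\end{equation}
\end{claim}

\begin{proof}
An edge of $E''\setminus U$ either was covered before or has an endpoint of price $1$. Condition (S4) survives because $F$ shrinks and $R_{j-1}$ is nondecreasing. Each degree in $U$ grows by at most $\beta_{j-1}$. At most $4P_{j-1}/\beta_{j-1}=4\eps\mu$ prices are raised. The quantity $|F|/\beta_{j-1}$ drops by at most $4\eps\mu$, which lowers the right side of (S3) by at most $9\eps\mu$. So the additive error in (S3) grows by at most $13\eps\mu$.
\end{proof}

\paragraph{The subroutine RAISE.} This is a discrete version of one batch from Section~\ref{sec:overview}.

\begin{claim}\label{cl:raise}
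Let $1\le j\le K-1$. Suppose we are given prices $y^0$ in $[0,1]$ that are multiples of $\eps$, and an edge-set $U$ of maximum degree at most $4\beta_{j-1}$. In $O(|U|\log n+B|H|/\eps^2)$ time we can find $H\subseteq U$ and prices $y\ge y^0$ of the same kind, such that:
\begin{enumerate}
\item[(a)] Every edge $(u,v)\in U\setminus H$ has $y_u+y_v\ge1-12\eps$.
\item[(b)] $\sum_v(y_v-y_v^0)\le(1+\eps)\,\alpha\,|H|/\beta_j$.
\item[(c)] Every node $v$ has $\deg_v(H)\le3\beta_j$ and $\displaystyle\frac{\deg_v(H)}{\beta_j}\le\frac{y_v-y_v^0}{\alpha\,\sigma_j(y_v)}+12\eps$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $\beta=\beta_j$ and $\sigma=\sigma_j$. For an integer $d\ge0$, let $h_v(d)$ be the solution $h\ge y_v^0$ of
\begin{equation}\label{eq:h}
\frac{h-y_v^0}{\sigma(h)}=\frac{\alpha d}{\beta}.
\end{equation}
By Observation~\ref{ob:slope}, $0<h_v(d+1)-h_v(d)\le2/\beta\le\eps/2$. We abbreviate $h_v=h_v(\deg_v(H))$.

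Start with $H=\emptyset$ and $y=y^0$, and apply the following steps as long as possible.
\begin{itemize}
\item If $(u,v)\in U\setminus H$ and $y_u+y_v<1-12\eps$, insert $(u,v)$ into $H$.
\item If $(u,v)\in H$ and $y_u+y_v>1$, delete $(u,v)$ from $H$.
\end{itemize}
After every $\lfloor\eps\beta/2\rfloor$ steps that involve a node $v$, we {\em refresh} it. This sets $y_v$ to a multiple of $\eps$ in $[h_v-3\eps,h_v-\eps]$, or to $y_v^0$ if that is larger. It suffices here to know $h_v$ within $\eps/2$, which takes one binary search in the table of $\sigma$. Between two refreshes $h_v$ moves by at most $\eps$. So at all times
\begin{equation}\label{eq:track}
\max(y_v^0,\,h_v-4\eps)\le y_v\le h_v .
\end{equation}
Right after an insertion of $(u,v)$ we have $h_u+h_v\le1-12\eps+8\eps+\eps=1-3\eps$. Hence no $h_v$ or $y_v$ ever exceeds $1$. Right before a deletion of $(u,v)$ we have $h_u+h_v>1$.

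\medskip\noindent{\em Running time.} The last two inequalities show that every step decreases the potential
\[
\Phi=\sum_v\sum_{d=1}^{\deg_v(H)}h_v(d)-(1-\eps)|H|
\]
by at least $\eps$. Initially $\Phi=0$, and always $\Phi\ge-|H|\ge-|U|$. The process therefore stops, and it takes at most $|H|/\eps$ steps, where $H$ is the final set. Since $\eps\beta\ge4$, there are $O(|H|/(\eps^2\beta))$ refreshes. We keep a list of the edges to which a step applies. A step changes this list in constant time, and a refresh updates it by scanning the at most $4B\beta$ edges at the node. The time bound follows.

\medskip\noindent{\em Correctness.} Part (a) is the stopping condition. At the end, every edge $(u,v)\in H$ has $y_u+y_v\le1$. So $\sigma(y_u)+\sigma(y_v)\le1$ by properties 1 and 2 of Theorem~\ref{th:rates}. By equation~\eqref{eq:track} and the Lipschitz bound, $\sigma(h_u)+\sigma(h_v)\le1+\eps$. Now equation~\eqref{eq:h} gives
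\[
\sum_v(y_v-y_v^0)\le\sum_v(h_v-y_v^0)=\frac\alpha\beta\sum_{(u,v)\in H}\bigl(\sigma(h_u)+\sigma(h_v)\bigr)\le(1+\eps)\frac{\alpha|H|}\beta ,
\]
which is part (b). The left side of equation~\eqref{eq:h} at $h=h_v$ is at most $3$. By Observation~\ref{ob:slope} and equation~\eqref{eq:track}, it is also at most $(y_v-y_v^0)/\sigma(y_v)+12\eps$. Dividing by $\alpha\ge1$ gives part (c).
\end{proof}

\subsection{From one level to the next: Proof of Lemma~\ref{lm:advance}}\label{sec:advance}

Call CATCH-UP, and let $(y^0,F^0,U^0)$ be the result. Apply Lemma~\ref{lm:split} to $F^0$ a total of $\log B$ times. This yields a set $F^1$ with no repeated edge such that
\begin{equation}\label{eq:halved}
\frac{|F^1|}{\beta_j}\ge\frac{|F^0|}{\beta_{j-1}},\qquad
\frac{\deg_v(F^1)}{\beta_j}\le\frac{\deg_v(F^0)/B+2}{\beta_j}\le\frac{\deg_v(F^0)}{\beta_{j-1}}+\eps .
\end{equation}
Call RAISE on $y^0$ and $U^0$ to get $y$ and $H$. We return $(y,F,U)$, where $F$ is the multiset union of $F^1$ and $H$, and $U=H$.

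The multiplicities in $F$ are at most two. Condition (S1) holds for the edges of $U^0\setminus H$ by Claim~\ref{cl:raise}(a). It holds for the edges outside $U^0$ because $y\ge y^0$. Condition (S2) is part of Claim~\ref{cl:raise}(c). Condition (S3) follows from equations~\eqref{eq:catchup} and~\eqref{eq:halved} and Claim~\ref{cl:raise}(b). Finally, by Claim~\ref{cl:catchup}, equation~\eqref{eq:halved}, Claim~\ref{cl:raise}(c) and equation~\eqref{eq:R},
\[
\frac{\deg_v(F)}{\beta_j}\le\frac{R_{j-1}(y_v^0)}\alpha+13(j-1)\eps+\eps+\frac{y_v-y_v^0}{\alpha\,\sigma_j(y_v)}+12\eps\le\frac{R_j(y_v)}\alpha+13j\eps .
\]
This is (S4). The running time is the sum of the times of the three stages. \qed

\subsection{Approximation guarantee from summaries: Proof of Lemma~\ref{lm:extract}}\label{sec:extract}

Call CATCH-UP with $j=K$, and let $(y,F,U)$ be the result. Using Theorem~\ref{th:static}, compute a $(1+\eps)$-approximate maximum matching $M$ in $F\cup U$. This meets the time bound. It remains to show that $\Opt(F\cup U)$ is large.

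Let $w(e)$ be the multiplicity of $e$ in $F$ divided by $\beta_{K-1}$, so that $w(e)\le\eps$. Let $M^*$ be a maximum matching in $E''$. For the analysis only, we treat $M^*\cap U$ as a last batch. Put
\[
w'(u,v)=\max(0,\,1-y_u-y_v)/\alpha\quad\text{for }(u,v)\in M^*\cap U,
\]
and $w'=0$ elsewhere. By (S1), every edge $(u,v)\in M^*$ has $y_u+y_v+\alpha w'(u,v)\ge1-12\eps$. Summing over $M^*$ and using equation~\eqref{eq:catchup}, we get
\begin{equation}\label{eq:size}
(1-12\eps)\,|M^*|\le(1+\eps)\,\alpha\,(w+w')(E'')+13K\eps\mu .
\end{equation}

We next check the node constraints. Since $M^*$ is a matching, $W_v(w')\le(1-y_v)/\alpha$. Equation~\eqref{eq:R} and $\sigma_K\le1$ give $R_{K-1}(y_v)+(1-y_v)\le R_K(1)\le\alpha$. So (S4) implies that $W_v(w+w')\le1+13K\eps$. Thus $x=(w+w')/(1+13K\eps)$ is a fractional matching.

Now take any set of $2r+1$ nodes, with $r\ge1$. Some node in it is not matched by $M^*$ inside the set. Within the set this node receives weight only from $w$, and so at most $2r\eps$ in total. Each of the other $2r$ nodes receives at most $1$. Hence $x$ puts weight at most $(1+\eps)r$ inside the set. Theorem~\ref{th:edmonds}, applied to $x/(1+\eps)$, gives
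\[
\Opt(F\cup U)\ge\frac{(w+w')(E'')}{(1+\eps)(1+13K\eps)} .
\]
Together with equation~\eqref{eq:size}, this proves the lemma. \qed

\subsection{Handling edge insertions and deletions: Proof of Theorem~\ref{th:tradeoff}}\label{sec:schedule}

Let $E^{(t)}$ be the edge-set after $t$ updates. We keep a log of the updates, and we store $E$ in a balanced search tree that is modified by path copying. This costs $O(\log n)$ per update, and it lets us read $E^{(t)}$ at any later time.

\subsubsection{The algorithm}

For every scale $\mu$, every level $j\in\{1,\dots,K\}$ and every multiple $\tau$ of $P_j$, there is a {\em job} $(j,\tau)$. The jobs with $\tau=0$ are complete from the outset, and they return the summary $(0,\emptyset,\emptyset)$ or the empty matching. Every other job runs in the background while we handle the updates $\tau,\dots,\tau+P_j-1$.

A job $(1,\tau)$ takes the level-$0$ summary of $E^{(\tau)}$ as its input. A job $(j,\tau)$ with $j\ge2$ takes the output of the latest level-$(j-1)$ job of its scale that was completed before update $\tau$. It also takes the updates from the start of that job up to time $\tau$, of which there are at most $2P_{j-1}$. If $j<K$, the job computes a level-$j$ summary of $E^{(\tau)}$ by Lemma~\ref{lm:advance}. If $j=K$, it computes a matching $M\subseteq E^{(\tau)}$ by Lemma~\ref{lm:extract}, and discards all but $\mu$ of its edges if it has more.

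Each such computation has a budget of $c'P_jB\eps^{-3}\log n$ operations, for a large constant $c'$. The job {\em fails} if it exceeds the budget, or if its input comes from a failed job. A failed job of level $K$ sets $M=\emptyset$.

The results are collected in one edge-set $Z\subseteq E$, which is the union of at most two matchings per scale. Having computed $M$, a level-$K$ job first adds to $Z$ the edges of $M$ that are currently in $E$. It then removes the matching of the previous level-$K$ job of its scale. An edge deleted from $E$ is removed at once from these matchings and from $Z$. All degrees in $Z$ are $O(\log n)$. The output of our algorithm is a $(1+\eps)$-approximate maximum matching in $Z$, maintained by Theorem~\ref{th:gp}.

\subsubsection{Bounding the update time}

A level-$K$ job makes at most $2\mu\le2P_K/\eps$ changes to $Z$, and each costs $O(\eps^{-2}\log n)$. Hence every job of level $j$ performs $O(P_jB\eps^{-3}\log n)$ operations, and we spread them evenly over its $P_j$ updates. There are $O(K\log n)$ jobs running at any time. The worst-case update time is therefore
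\[
O(KB\eps^{-3}\log^2n)=O(\Delta^{1/K}K^7\log^2n).
\]

\subsubsection{Correctness}

Fix a time $t$ with $\Opt(E^{(t)})>0$, and consider the scale with
\begin{equation}\label{eq:scale}
\mu/2<\Opt(E^{(t)})\le\mu .
\end{equation}
A matching leaves $Z$ only after its successor has been added. So there is a job $(K,\tau_K)$ with $0\le t-\tau_K\le2P_K-2\le2\eps\mu$ whose matching $M$ lies in $Z$ at time $t$, apart from edges deleted after time $\tau_K$. Let $(K-1,\tau_{K-1}),(K-2,\tau_{K-2}),\dots$ be the jobs from which its input descends. This chain ends at level $1$ or at a job with $\tau=0$. The graph may have had a much larger matching when these jobs started, so the next claim needs a proof.

\begin{claim}\label{cl:nofail}
No job in this chain fails.
\end{claim}

\begin{proof}
We have $t-\tau_j\le\sum_{i\ge j}2P_i\le4P_j$. By equation~\eqref{eq:scale}, $E^{(t)}$ has a vertex cover with at most $2\mu$ nodes. Consider a multiset of edges of $E^{(\tau_j)}$ with multiplicities at most two and maximum degree at most $d$. At most $2d\mu$ of its elements lie in $E^{(t)}$, and at most $8P_j$ do not. So it has at most $2d\mu+8P_j$ elements.

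Now let $(y,F,U)$ be any level-$j$ summary of $E^{(\tau_j)}$, with $1\le j\le K-1$. By (S2) and (S4), the degrees in $U$ and $F$ are at most $3\beta_j$. Hence $|U|,|F|=O(\mu\beta_j)$. Then (S3) gives $\sum_vy_v=O(\mu)$, so $O(\mu/\eps)$ prices are nonzero. Thus the summary has size $O(\mu\beta_j)$. Likewise, if the chain reaches level $1$, its input has size $|E^{(\tau_1)}|=O(\mu\beta_0)$.

We go through the chain in increasing order of level. By Lemma~\ref{lm:advance}, a job of level $j<K$ whose input is a valid summary needs
\[
O(\mu\beta_{j-1}(\log n+\eps^{-2}))=O(P_jB\eps^{-3}\log n)
\]
time. By Lemma~\ref{lm:extract}, the job of level $K$ needs $O(\mu\beta_{K-1}\eps^{-1}\log n)=O(P_KB\eps^{-3}\log n)$ time. Both are within budget when $c'$ is large enough.
\end{proof}

By Claim~\ref{cl:nofail} and Lemma~\ref{lm:extract}, either $|M|=\mu\ge\Opt(E^{(t)})$, or
\[
\Opt(E^{(\tau_K)})\le(1+O(K\eps))\,\alpha\,|M|+O(K\eps\mu).
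\]
At most $2\eps\mu$ updates separate the times $\tau_K$ and $t$. So $\Opt(Z)\ge|M|-2\eps\mu$ and $\Opt(E^{(t)})\le\Opt(E^{(\tau_K)})+2\eps\mu$. By equation~\eqref{eq:scale}, all the additive errors are $O(K\eps)\cdot\Opt(E^{(t)})$. The approximation ratio of our output is thus at most
\[
(1+O(K\eps))\,\alpha\;\le\;2-\frac{\gamma'}K+O\!\left(\frac1{cK}\right).
\]
The hidden constant is absolute, and $\gamma'>\gamma$. For large enough $c$ the ratio is at most $2-\gamma/K$. This proves Theorem~\ref{th:tradeoff}. \qed

\section{Open Problems}\label{sec:open}

The main question left open is whether ratio $2-\Omega(1)$ is possible for the matching version in polylogarithmic update time, even with randomization. Theorem~\ref{th:batch} shows that an advantage of about $2/K$ is the most one can guarantee for $K$ arbitrary batches whose weights are fixed irrevocably. This is a limit on our method, and not a lower bound for dynamic algorithms. A constant advantage was recently ruled out for single-pass semi-streaming algorithms~\cite{AJX26}, and it would be interesting to know whether those instances can be turned into a conditional lower bound on update time.

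Two further questions concern deterministic algorithms with polylogarithmic update time. Can they achieve a constant advantage in the value version? Can they maintain a maximal matching? Our matching has a better ratio than a maximal one guarantees, but it need not be maximal.

\end{document}
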